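# Support varieties of simple modules, line bundle cohomology and tilting modules in good characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every good characteristic, the support varieties over the first Frobenius kernel of the simple modules, the line bundle cohomology groups and the tilting modules of a semisimple simply connected group. For simple modules this removes the hypothesis that Lusztig's character formula holds. For line bundle cohomology it proves Hardesty's conjecture. For tilting modules it proves Humphreys' conjecture and extends it to primes below the Coxeter number.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $G$ be $GL_n$ or a simply connected simple group not of type A, and assume that **$p$ is good** for $G$. Our results on $L(\lambda)$, $H^i(\lambda)$ and $T(\lambda)$ pass to all semisimple simply connected groups, by restriction from $GL_n$ to $SL_n$ and the Künneth formula.

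By [FP, SFB], the support variety of a finite-dimensional $G$-module $M$ over the Frobenius kernel $G_1$ is
$$V(M)=\{0\}\cup\{u\in\mathfrak g:\ u^{[p]}=0,\ M\text{ is not free over }k[u]/(u^p)\}.$$
It is a closed $G$-stable subset of the nilpotent cone $\mathcal N$.

Fix a maximal torus $T$ and a Borel subgroup $B=TN$ whose roots are negative. We write $\mathfrak t,\mathfrak n$ for the Lie algebras of $T,N$. Let $X,\Phi,W,h$ be the weight lattice, root system, Weyl group and Coxeter number. Fix $\rho\in X$ pairing to $1$ with each simple coroot.

For $\lambda\in X$, the set
$$\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda+\rho,\alpha^\vee\rangle\in p\mathbb Z\}$$
is the root system of a Levi factor of a parabolic subgroup $P$. Let $\mathfrak u_P$ be the Lie algebra of the unipotent radical of $P$. The Richardson orbit closure $R_\lambda=G\cdot\mathfrak u_P$ depends only on the $W$-class of $\Phi_\lambda$. Nakano, Parshall and Vella [NPV, 6.2.1 and 7.4.1] proved that, for dominant $\lambda$,
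$$V(L(\lambda))\subseteq V(H^0(\lambda))=R_\lambda .\tag{1.1}$$

### Simple modules and line bundle cohomology

Equality in (1.1) was known for $p$-regular weights (Jantzen; see [NPV]). Drupieski, Nakano and Parshall [DNP] proved it for all weights, assuming that $p\ge h$ and that Lusztig's character formula holds. That formula can fail for primes exponentially large in $h$ [Wi].

Hardesty [Ha1] conjectured that every nonzero $H^i(\lambda)=H^i(G/B,\mathscr L(\lambda))$ has the same support as $H^0(w\cdot\lambda)$, where $w\in W$ and $w\cdot\lambda$ is dominant. He proved this for $SL_2$ and $SL_3$.

One theorem settles both problems. Let $U=U(\mathfrak g)$, and let $\chi_\lambda:U^G\to k$ be the Harish-Chandra character of $\lambda$.

**Theorem A.** *If $M\ne0$ is a finite-dimensional $G$-module on which $U^G$ acts by $\chi_\lambda$, then $V(M)=R_\lambda$. In particular:*

1. *$V(L(\lambda))=R_\lambda$ for every dominant $\lambda$.*
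2. *For all $\lambda\in X$ and all $i$, every nonzero subquotient of $H^i(\lambda)$ has support $R_\lambda$.*

### Tilting modules

Let $Y=\mathbb Z\Phi$, and let $W_a=W\ltimes Y$ act on $X$ with $t_\mu\nu=\nu+p\mu$. Let ${}^fW$ be the set of minimal representatives of $W\backslash W_a$. Lusztig [Lu] attaches a nilpotent orbit $O_w$ to the two-sided Kazhdan–Lusztig cell of $w\in W_a$. As usual, we identify nilpotent orbits in different good characteristics through their weighted Dynkin diagrams. This preserves the closure order.

For dominant $\lambda$, write $\lambda+\rho=w_\lambda\nu$, where $0\le\langle\nu,\alpha^\vee\rangle\le p$ for all $\alpha>0$ and $w_\lambda\in W_a$ is as long as possible. Then $w_\lambda\in{}^fW$ labels the alcove whose lower closure contains $\lambda$.

**Theorem B.** *For every dominant $\lambda$, the indecomposable tilting module $T(\lambda)$ satisfies*
$$V(T(\lambda))=\overline{O_{w_\lambda}}.$$

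Humphreys [Hu] conjectured this for $p\ge h$. The best previous results are as follows.

- Cooper [Co] treated $GL_n$ for $p=2$, and Hardesty [Ha2] treated $SL_n$ for $p>n+1$.
- Achar, Hardesty and Riche [AHR1, Theorem 1.1] proved the inclusion $\supseteq$ for $p>h$, and equality for $p$ larger than a non-explicit bound.
- Achar and Hardesty [AH2] proved, for $p>h$, the variant for the support of $H^\bullet(G_1,T(\lambda))$.
- Ostrik (in type A) and Bezrukavnikov [Be1] proved the quantum analogue.

As explained in [AR2], the remaining obstacle was the compatibility of the $p$-canonical basis with ordinary cells. Let $b_w$ and ${}^pb_w$, for $w\in{}^fW$, be the Kazhdan–Lusztig and $p$-canonical bases of the antispherical module.

**Theorem C.** *If $b_y$ occurs in ${}^pb_w$, then $O_y\subseteq\overline{O_w}$. Consequently, every antispherical Kazhdan–Lusztig cell is a union of $p$-cells.*

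The second assertion was predicted for $p>h$ in [AHR2].

Section 2 proves Theorem A and is independent of the rest. Section 3 shows that a quantum dimension test, of the kind used in [NPV, Ha1], determines the support of a tilting module exactly. Section 4 shows that parity complexes generate each support-defined subcategory of coherent sheaves on the Springer resolution. Sections 5 and 6 deduce Theorems B and C.

## 2. Proof of Theorem A

We test $M$ on hypersurfaces $U/(z)$ with $z$ central, in the spirit of [AB, NP]. The new point is to let $z$ mix the $p$-centre with the Harish-Chandra centre. We write $\operatorname{pd}$ for projective dimension.

The map $\xi(x)=x^p-x^{[p]}$ from $\mathfrak g$ to the centre of $U$ is $p$-semilinear and $G$-equivariant. Its image kills every $G$-module and generates a polynomial algebra $Z_p$ over which $U$ is finite.

Put $S=S(\mathfrak t)$. For $z\in U^T$, define $\gamma(z)\in S$ by $z\equiv\gamma(z)\pmod{\mathfrak nU}$. The Harish-Chandra theorem [Ja2, §9] says that $\gamma$ maps $U^G$ isomorphically onto the invariants of the dot action of $W$ on $S$. We have $\chi_\lambda(c)=\gamma(c)(\lambda)$. Let $\mathfrak m_\mu\subset S$ be the maximal ideal of the differential of a weight $\mu$.

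In the next three lemmas, $M\neq0$ is any finite-dimensional $G$-module.

**Lemma 2.1.** *Let $\mu$ be a maximal weight of $M$. Let $z\in U^T$ be central, with $zM=0$ and $0\ne\gamma(z)\in\mathfrak m_\mu^2$. Then $\operatorname{pd}_{U/(z)}M=\infty$.*

*Proof.* Put $\bar U=U/(z)$ and $\bar S=S/(\gamma(z))$. The $(S,U)$-bimodule $Q=U/\mathfrak nU$ is $X$-graded, and its graded pieces are free over $S$. The element $z$ acts on $Q$ as the non-zero-divisor $\gamma(z)$. Hence $Q\otimes^L_U\bar U$ equals $\bar Q=Q/\gamma(z)Q$, whose graded pieces are free over $\bar S$.

Suppose that $\operatorname{pd}_{\bar U}M<\infty$, and choose a finite $X$-graded projective resolution $F_\bullet\to M$ over $\bar U$. Each graded piece of $\bar Q\otimes_{\bar U}F_\bullet$ is a bounded complex of projective $\bar S$-modules. The homology of the whole complex is
$$\operatorname{Tor}^{\bar U}_i(\bar Q,M)=\operatorname{Tor}^U_i(Q,M)=H_i(\mathfrak n,M).$$
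By maximality, $\mu$ is not a weight of $\bigwedge^i\mathfrak n\otimes M$ for $i>0$. So the piece of weight $\mu$ is a finite projective resolution of $M_\mu$, which is a nonzero sum of copies of $S/\mathfrak m_\mu$.

By Serre's theorem, the local ring $\bar S_{\mathfrak m_\mu}$ is regular. This contradicts $0\neq\gamma(z)\in\mathfrak m_\mu^2$. ∎

**Lemma 2.2.** *Let $0\ne u\in\mathfrak g$ satisfy $u^{[p]}=0$. If $u\notin V(M)$, then $\operatorname{pd}_{U/(u^p)}M<\infty$.*

*Proof.* The relative Chevalley–Eilenberg complex $U\otimes_{k[u]}\bigwedge^\bullet(\mathfrak g/ku)$ resolves $k$, since its associated graded complex is a Koszul complex. Tensoring with $M$ gives a finite resolution of $M$ with terms
$$U\otimes_{k[u]}\Big(\textstyle\bigwedge^i(\mathfrak g/ku)\otimes M\Big).$$
The module in parentheses is free over the Hopf algebra $k[u]/(u^p)$, because $M$ is. So each term is free over $U/(u^p)$. ∎

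**Lemma 2.3.** *Let $z_0,z$ be central elements of $U$ killing $M$. Suppose that $z_a=z_0+az$ is nonzero for every $a\in k$. If $\operatorname{pd}_{U/(z_0)}M<\infty$, then $\operatorname{pd}_{U/(z_a)}M<\infty$ for all but finitely many $a$.*

*Proof.* Let $d=\operatorname{pd}_{U/(z_0)}M$ and $R=U[t]/(z_0+tz)$. Since $U$ is a domain and each $z_a$ is nonzero, $R$ is flat over $k[t]$. Resolve $M[t]$ by finitely generated free $R$-modules, with syzygies $\Omega^i$. Setting $t=a$ gives a free resolution of $M$ over $U/(z_a)$.

The module $E=\operatorname{Ext}^{d+1}_R(M[t],\Omega^{d+1})$ is finite over $Z_p[t]$ and is killed by $\xi(\mathfrak g)$. It is therefore finite over $k[t]$. Moreover,
$$E/tE\hookrightarrow\operatorname{Ext}^{d+1}_{U/(z_0)}(M,\Omega^{d+1}/t\Omega^{d+1})=0 .$$
So $E$ is killed by some nonzero $f\in k[t]$. After inverting $f$, the syzygy $\Omega^d$ becomes projective. Thus $\operatorname{pd}_{U/(z_a)}M\le d$ whenever $f(a)\ne0$. ∎

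**Proof of Theorem A.** If $L(\mu)$ is a composition factor of $M$, then $\chi_\mu=\chi_\lambda$. Hence $\mu\in W\cdot\lambda+pX$ and $R_\mu=R_\lambda$. By (1.1), $V(M)\subseteq R_\lambda$.

For the converse, let $\mu$ be a maximal weight of $M$, and let $P$ be a parabolic subgroup with Levi root system $\Phi_\mu$. We must show that $\mathfrak u_P\subseteq V(M)$.

*Step 1: a hypersurface over which $M$ has infinite projective dimension.* The differentials of the simple roots are linearly independent, and $p$ is good. So there is $x\in\mathfrak t$ such that $d\alpha(x)=0$ exactly for $\alpha\in\Phi_\mu$. Put $y=x^{[p]}$.

Let $W'\subseteq W$ be the dot-stabilizer of $\mathfrak m_\mu$. Since $X/Y$ has no $p$-torsion, $W'$ is the image of the stabilizer of $\mu+\rho$ in $W_a$. It is therefore generated by the $s_\alpha$ with $\alpha\in\Phi_\mu$. As $d\alpha(y)=d\alpha(x)^p$, the function $y-\mu(y)\in S$ is $W'$-invariant.

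Choose $g\in S$ congruent to $1$ modulo $\mathfrak m_\mu$ and lying in the square of every other maximal ideal in the dot-orbit of $\mathfrak m_\mu$. Replacing $g$ by the product of its $W'$-conjugates, we may assume that it is $W'$-invariant. There is then $c\in U^G$ with
$$\gamma(c)=\sum_{w\in W/W'}w\cdot\big(g\,(y-\mu(y))\big)\equiv y-\mu(y)\pmod{\mathfrak m_\mu^2}.$$
In particular $\chi_\mu(c)=0$, so $cM=0$ by hypothesis.

Put $z=\xi(x)+c$. Since $\mu(y)=\mu(x)^p$,
$$\gamma(z)=(x-\mu(x))^p-(y-\mu(y))+\gamma(c)\in\mathfrak m_\mu^2 .$$
If $\gamma(z)=0$, add to $c$ the square of a nonzero element of $\ker\chi_\mu$. Lemma 2.1 now gives $\operatorname{pd}_{U/(z)}M=\infty$.

*Step 2: degeneration.* Let $0\ne u\in\mathfrak u_P$. By (1.1), $u^{[p]}=0$. Consider the pencil
$$z_a=u^p+az=\xi(u+a^{1/p}x)+ac .$$
For $a\ne0$, the orbit of $a^{1/p}x$ under the unipotent radical of $P$ is all of $a^{1/p}x+\mathfrak u_P$. Indeed, this orbit is closed, and it is open because $\operatorname{ad}x$ is invertible on $\mathfrak u_P$.

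Since $c$ is $G$-invariant, $z_a$ is therefore $G$-conjugate to $az$. Twisting by an element of $G$ preserves the isomorphism class of the $U$-module $M$. Hence $\operatorname{pd}_{U/(z_a)}M=\infty$ for all $a\neq0$. Lemma 2.3 gives $\operatorname{pd}_{U/(u^p)}M=\infty$, and Lemma 2.2 gives $u\in V(M)$.

*Step 3: the two special cases.* Statement (1) is immediate. For (2), it suffices to show that $U^G$ acts by $\chi_\lambda$ on the sheaf $\mathscr L(\lambda)$. The action of $\mathfrak g$ on this sheaf induces its action on cohomology.

View a local section near the base point as a function $f$ on an open subset of $G$, with $f(gb)=\lambda(b)^{-1}f(g)$. Evaluation at $1$ kills $\mathfrak nUf$ and has $\mathfrak t$-weight $\lambda$. So $(cf)(1)=\chi_\lambda(c)f(1)$ for $c\in U^G$. Since $c$ commutes with $G$, the same holds at every point. ∎

## 3. Jordan blocks on tilting modules

Fix $0\ne u\in\mathfrak g$ with $u^{[p]}=0$, and an associated cocharacter $\phi$ [Ja3, §5]. It grades every $G$-module, and $u$ has degree $2$. Fix a $W$-invariant inner product on rational cocharacters. We use two standard facts.

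- **Optimality** [Pr]. If all components of $u$ have weight at least $2$ for a rational cocharacter $\psi$, then $\|\psi\|\ge\|\phi\|$.
- **Surjectivity** [Ja3, 5.8]. The map $\operatorname{ad}u:\mathfrak g_{j-2}\to\mathfrak g_j$ is surjective for $j>0$.

Since $(\operatorname{ad}u)^p=0$, the second fact gives
$$\mathfrak g_j=0\quad\text{for }|j|>2p-2.\tag{3.1}$$

For a graded $k[u]/(u^p)$-module $M$, put $\widehat H(M)=\ker(u)/u^{p-1}M$. This functor takes short exact sequences to sequences that are exact in the middle.

**Lemma 3.1.** *The degrees occurring in $\widehat H(M)$ are bounded above, uniformly over all $G$-modules $M$ with a good filtration.*

*Proof.* It suffices to treat $A=k[G/N]=\bigoplus_\lambda H^0(\lambda)$. This is a finitely generated algebra on which $u$ acts as a derivation. The subalgebra $A^u=\ker u$ contains all $p$-th powers, so it is finitely generated and $A$ is finite over it. Also $u^{p-1}A$ is an ideal of $A^u$. Thus $\widehat H(A)$ is a finitely generated graded algebra, and it is enough to show that its homogeneous elements of positive degree are nilpotent.

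Let $a$ be a closed point of $\operatorname{Spec}A$ at which $u^{p-1}A$ vanishes. For $g\in A$ with $g(a)=0$, we have
$$0=u^{p-1}(g^{p-1})(a)=(p-1)!\,(ug)(a)^{p-1}.$$
So the vector field $u$ vanishes at $a$. By the Nullstellensatz for $A^u$, it remains to show that every element of positive degree in $H^0(\lambda)$ vanishes at $a$.

Evaluation at $a$ is a vector $v\in H^0(\lambda)^*$ with $uv=0$. We must show that $v$ has no component of negative degree. Since $G/N$ is dense in $\operatorname{Spec}A$, the vector $v$ lies in the closed cone over the orbit of the highest weight line.

Suppose $v\ne0$, and let $v_0$ be its component of lowest degree $m$. Then $v_0=\lim_{t\to0}t^{-m}\phi(t)v$ lies in the same cone, and $uv_0=0$. The scheme-theoretic stabilizer $Q$ of $kv_0$ is a reduced parabolic subgroup, because ample line bundles on flag varieties are very ample [Ja1, II.8.5]. It contains the image of $\phi$, and $u\in\operatorname{Lie}Q$.

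Choose a maximal torus of $Q$ containing the image of $\phi$. Let $\eta$ be the weight of $v_0$, and let $\eta^*$ be the rational cocharacter dual to $\eta$. Every root of $Q$ is nonnegative on $\eta^*$. Optimality therefore gives $\|\phi+\varepsilon\eta^*\|\ge\|\phi\|$ for all rational $\varepsilon>0$. Hence $m=\langle\eta,\phi\rangle=(\eta^*,\phi)\ge0$. ∎

For a prime $\ell$, put $\zeta_\ell=\exp(\pi i/\ell)$. For $f=\sum a_\mu e^\mu\in\mathbb Z[X]$, write
$$f(\phi(\zeta_\ell))=\sum a_\mu\,\zeta_\ell^{\langle\mu,\phi\rangle},$$
where $\phi$ has been conjugated into $T$.

**Proposition 3.2.** *If $M$ is a tilting module, then $(\operatorname{ch}M)(\phi(\zeta_p))$ is a nonnegative real number. It is nonzero if and only if $u\in V(M)$.*

*Proof.* Decompose $M$ into graded Jordan blocks $J(n,c)$, with $1\le n\le p$ and degrees $c-n+1,c-n+3,\dots,c+n-1$.

Suppose that $J(n,c)$ occurs with $n<p$. The module $J(n,0)$ is self-dual, of dimension prime to $p$, so its tensor square has a trivial summand. Thus $J(1,2rc)$ is a summand of $M^{\otimes 2r}$ for every $r\geq1$. These tensor powers are tilting, so Lemma 3.1 forces $c\le0$. The same argument for $M^*$ gives $c\ge0$.

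So every non-free block has $c=0$, and contributes $\sin(n\pi/p)/\sin(\pi/p)>0$ to the character value. Every free block contributes $0$. ∎

Related results on Jordan blocks appear in [HM] for classical groups and in [BFRSW] for regular nilpotent elements.

## 4. Parity complexes with a support condition

From now on, $Z$ denotes a nonempty closed $G$-stable subset of $\mathcal N$.

### 4.1. Canonical bases

We specialize the Hecke algebra at $v=1$. Let $C_w$ and ${}^pC_w$ be the Kazhdan–Lusztig and $p$-canonical bases of $\mathbb ZW_a$, so that $C_s=1+s$. We use the following properties [JW].

- Both bases have nonnegative structure constants, and ${}^pC_w\in C_w+\sum_{y<w}\mathbb Z_{\ge0}C_y$.
- If $ws<w$, then ${}^pC_w\,s={}^pC_w$.
- For fixed $w$, we have ${}^\ell C_w=C_w$ for all large primes $\ell$.

We also use two facts about cells. First, $y\le_{LR}w$ if and only if $O_y\subseteq\overline{O_w}$ [Be2]. Second, each set $\{y\in{}^fW:O_y=O\}$ is a single right cell [LX].

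Identify the antispherical module $\operatorname{sgn}\otimes_{\mathbb ZW}\mathbb ZW_a$ with $\mathbb Z[Y]$ by $1\otimes t_\mu=e^\mu$. For $w\in{}^fW$, put $b_w=1\otimes C_w$ and ${}^pb_w=1\otimes{}^pC_w$.

### 4.2. Known results on coherent sheaves

Work over $\mathbb F=k$ or $\mathbb C$. All functors are derived. Let
$$\pi:\widetilde{\mathcal N}=G\times^B\mathfrak n\to\mathcal N$$
be the Springer resolution, with $\mathbb G_m$ acting on $\mathfrak g$ with weight $-2$. Normalize the grading shift so that an invariant polynomial of degree $d$ is a morphism $\mathcal O\to\mathcal O\langle2d\rangle$. Put $\{1\}=[1]\langle-1\rangle$.

Let $D$ be the direct factor of $D^b\mathrm{Coh}^{G\times\mathbb G_m}(\widetilde{\mathcal N})$ on which the centre of $G$ acts trivially. It is Hom-finite and Krull–Schmidt. Let $D_Z$ be the full subcategory of objects supported on $\pi^{-1}(Z)$.

Define the class map from the Grothendieck group of $D$ to $\mathbb Z[Y]$ by
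$$\operatorname{cl}(\mathcal O(\mu)\langle n\rangle)=(-1)^ne^\mu .$$
A sheaf in $D$ is the same as a finite graded $B$-equivariant $\mathbb F[\mathfrak n]$-module $H$ with weights in $Y$. In these terms,
$$\operatorname{cl}(H)=\prod_{\alpha>0}(1-e^\alpha)\cdot\sum_n(-1)^n\operatorname{ch}H^n .\tag{4.1}$$
Let $K^{\mathbb F}_Z\subseteq\mathbb Z[Y]$ be the group of classes of objects of $D_Z$, and write $K_Z=K_Z^k$.

We use four known results.

**(F1) Parity complexes** ([AHR1, §§2–3], [AR1, §9]). For each simple reflection $s\in W_a$ there is a self-adjoint wall-crossing functor $\Xi_s$ on $D$. It acts on classes as right multiplication by $1+s$, and it preserves every $D_Z$. (For $s\in W$ it is a twisted push–pull through $T^*(G/P_s)$. For the affine reflection it is a conjugate of such a functor under the braid action of [BR]. All these correspondences lie over $\mathcal N$.)

Let $\mathsf P$ consist of the sums of summands of the objects $\Xi_{s_1}\cdots\Xi_{s_r}\mathcal O\{n\}$. Then $\mathsf P$ generates $D$, and $\operatorname{Hom}(\mathsf P,\mathsf P[i])=0$ for $i\ne0$.

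**(F2) Silting complexes** ([AH1, AH2]). There is an additive subcategory $\mathsf S\subset D^b\mathrm{Coh}^{G\times\mathbb G_m}(\mathcal N)$, closed under summands and $\{\pm1\}$, such that:

- $\operatorname{Hom}(\mathsf S,\mathsf S[i])=0$ for $i>0$;
- $\pi_*\mathsf P\subseteq\mathsf S$, and in particular $\mathcal O_{\mathcal N}\in\mathsf S$;
- the subcategory $\mathsf S_Z$ of objects supported on $Z$ generates all complexes supported on $Z$.

The last property comes from the main theorem of [AH2]. That theorem says that the indecomposable objects of $\mathsf S$ are, up to shift, extensions of the indecomposable tilting vector bundles on the orbits to the orbit closures. These bundles generate the equivariant derived category of each orbit.

**(F3) Classes.** Suppose that $\mathbb F=\mathbb C$, or that $G$ is not of type A, so that $p$ is odd and very good. The indecomposable objects of $\mathsf P$ are the $\mathcal E_w\{n\}$ with $w\in{}^fW$. The class of $\mathcal E_w$ is ${}^pb_w$ over $k$, and $b_w$ over $\mathbb C$.

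Indeed, the equivalence of [ARd, MR] identifies these objects with mixed tilting sheaves on the dual affine Grassmannian. Their standard multiplicities are computed in [AMRW, Theorem 7.4 and §7.2].

**(F4) Characteristic zero** ([Be1, Be2]). Over $\mathbb C$, the complex $\pi_*\mathcal E_w$ is either zero or has support $\overline{O_w}$.

Finally, write $*$ for the extension product of subcategories. By the Hom-vanishing above, the categories $\mathsf P[a]*\mathsf P[a+1]*\dots*\mathsf P[b]$ are closed under summands, and their union is the thick subcategory generated by $\mathsf P$ [IY, §2]. The same holds for $\mathsf S_Z$.

### 4.3. Generation

**Proposition 4.1.** *The triangulated category $D_Z$ is generated by $\mathsf P\cap D_Z$, using only shifts and cones.*

*Proof.* Let $j:\mathcal N\to\mathfrak g$ be the inclusion, and put $m=j\pi$. Call an object $\mathcal A\in D$ *nonnegative* if $\operatorname{Hom}(\mathcal A,\mathsf P[i])=0$ for all $i>0$.

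*Step 1: $\operatorname{Hom}(j_*\mathsf S,j_*\mathsf S[i])=0$ for $i>0$.*

The nilpotent cone is cut out by a regular sequence of homogeneous invariants. So $j$ is a composite of hypersurface inclusions $\iota$, each defined by an invariant of some degree $d\ge1$. For each of them there is a triangle
$$\mathcal G\{2d\}[1-2d]=\mathcal G\langle-2d\rangle[1]\longrightarrow\iota^*\iota_*\mathcal G\longrightarrow\mathcal G\longrightarrow .$$
By adjunction, $\operatorname{Hom}(\iota_*\mathcal G,\iota_*\mathcal G'[i])$ lies in an exact sequence between $\operatorname{Hom}(\mathcal G,\mathcal G'[i])$ and $\operatorname{Hom}(\mathcal G\{2d\},\mathcal G'[i+2d-1])$. So the required vanishing, for a family stable under $\{\pm1\}$, survives each pushforward.

*Step 2: every morphism $g:\mathcal E\to\mathcal F$, with $\mathcal E\in\mathsf P$ and $\mathcal F\in D_Z$, factors through a nonnegative object of $D_Z$.*

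First let $\mathcal E=\mathcal O$. By (F2) there is a triangle
$$\mathcal A_0\to\pi_*\mathcal F\to\mathcal B_0\to,$$
where $\mathcal A_0$ is an iterated extension of objects of $\mathsf S_Z[i]$ with $i\le0$, and $\mathcal B_0$ is an iterated extension of such objects with $i>0$. Since $\operatorname{Hom}(\mathcal O_{\mathcal N},\mathcal B_0)=0$, the section $\mathcal O_{\mathcal N}\to\pi_*\mathcal F$ given by $g$ lifts to $\mathcal A_0$.

Thus $\mathcal O_{\mathfrak g}\to m_*\mathcal F$ factors through $j_*\mathcal A_0$. By adjunction, $g$ factors through $m^*j_*\mathcal A_0$. This complex is bounded because $\mathfrak g$ is smooth, and it is supported on $\pi^{-1}(Z)$. Let $\mathcal A$ be its component in $D$. For $\mathcal E'\in\mathsf P$ and $i>0$, Step 1 gives
$$\operatorname{Hom}(\mathcal A,\mathcal E'[i])=\operatorname{Hom}(j_*\mathcal A_0,\,j_*\pi_*\mathcal E'[i])=0 .$$
So $\mathcal A$ is nonnegative.

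Next suppose that the claim holds for $\mathcal E$, and consider $g:\Xi_s\mathcal E\to\mathcal F$. The adjoint morphism $\mathcal E\to\Xi_s\mathcal F$ factors through a nonnegative $\mathcal A\in D_Z$. Hence $g$ factors through $\Xi_s\mathcal A\in D_Z$. This object is nonnegative because $\Xi_s$ is self-adjoint and preserves $\mathsf P$.

The claim also passes to sums, summands and shifts $\{n\}$. It therefore holds for all of $\mathsf P$.

*Step 3: induction.* Let $\mathcal F\in D_Z$. After a shift, $\mathcal F\in\mathsf P*\mathsf P[1]*\dots*\mathsf P[r]$. We induct on $r$, the case $r=0$ being clear. Choose a triangle
$$\mathcal E\xrightarrow{\,g\,}\mathcal F\to\mathcal F'\to,\qquad \mathcal E\in\mathsf P,\quad \mathcal F'\in\mathsf P[1]*\dots*\mathsf P[r].$$
By Step 2, $g$ factors through a nonnegative $\mathcal A\in D_Z$. Since $\operatorname{Hom}(\mathcal A,\mathcal F')=0$, the morphism $\mathcal A\to\mathcal F$ lifts to $\mathcal E$. Thus $g=g\theta$, where $\theta\in\operatorname{End}(\mathcal E)$ factors through $\mathcal A$.

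By Fitting's lemma, $\mathcal E=\mathcal E'\oplus\mathcal E''$ with $\theta$ invertible on $\mathcal E'$ and nilpotent on $\mathcal E''$. Then $\mathcal E'$ is a summand of $\mathcal A$, so it lies in $\mathsf P\cap D_Z$. Also $g$ vanishes on $\mathcal E''$.

The cone of $\mathcal E'\to\mathcal F$ is therefore a summand of $\mathcal F'$, and it lies in $D_Z$. The induction hypothesis applies to this cone. ∎

### 4.4. The support of a $p$-canonical basis element

**Proposition 4.2.** *If $w\in{}^fW$ and $O_w\subseteq Z$, then $b_w\in K_Z$ and ${}^pb_w\in K_Z$.*

*Proof.* We may assume that $Z=\overline{O_w}$.

*Step 1: $b_w\in K^{\mathbb C}_Z$.* Work over $\mathbb C$. The set $\Sigma=\{y:\mathcal E_y\in D_Z\}$ is a union of right cells, since the $\Xi_s$ preserve $D_Z$. The pushforward of $\mathcal O_{\pi^{-1}(Z)}$ has support $Z$. By Proposition 4.1, so does $\pi_*\mathcal E_y$ for some $y\in\Sigma$. By (F4), $O_y=O_w$. So $w$ lies in the right cell of $y$, and $w\in\Sigma$.

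*Step 2: $K_Z^{\mathbb C}\subseteq K_Z$.* The weighted Dynkin diagram of $O_w$ defines a parabolic subgroup $P$ and a proper morphism $G\times^P\mathfrak g_{\ge2}\to\mathfrak g$ over $\mathbb Z$. Its image $Z_{\mathbb Z}$ is closed, and its fibres over $\mathbb C$ and $k$ are the corresponding orbit closures.

Choose a valuation ring $R$ of $\mathbb C$ with residue field $\overline{\mathbb F}_p\subseteq k$. Let $H$ be a finite graded $B$-equivariant $\mathbb C[\mathfrak n]$-module supported on $Z$. Choose a finite graded $B_R$-stable $R[\mathfrak n]$-submodule $H_R$ spanning $H$.

The graded weight spaces of $H_R$ are finite and torsion-free over $R$, hence free. So $H_R\otimes_Rk$ has the same class as $H$, by (4.1). A power of the ideal of $Z_{\mathbb Z}$ kills $H$, and hence kills $H_R\otimes_Rk$. This proves Step 2, and shows that $b_w\in K_Z$.

*Step 3: ${}^pb_w\in K_Z$ when $G$ is not of type A.* By Proposition 4.1 and (F3), $K_Z$ is spanned by a subset of the $p$-canonical basis. By unitriangularity, ${}^pb_w$ has coefficient $1$ in the expansion of $b_w\in K_Z$. So ${}^pb_w$ belongs to this subset.

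*Step 4: ${}^pb_w\in K_Z$ when $G=GL_n$.* Call $x\in W_a$ *compatible* if ${}^pC_x$ lies in the two-sided ideal spanned by the $C_y$ with $y\le_{LR}x$. By Steps 1 and 2, it suffices to show that every element is compatible.

Suppose that $x$ lies in the left cell of the longest element $w_I$ of a finite parabolic subgroup $W_I$. Then $x$ has right descent set $I$. Hence $|W_I|\cdot{}^pC_x={}^pC_x\,C_{w_I}$, and $x$ is compatible. This covers all elements when $n\le2$.

A right star operation exchanges $xs$ and $xst$, where $st$ has order $3$ and $x$ is minimal in $x\langle s,t\rangle$. These two elements lie in the same right cell. They also lie in the same right $p$-cell, by the parabolic compatibility of $p$-cells [Je, §3] applied to $\langle s,t\rangle\cong S_3$. So each of ${}^pC_{xs}$ and ${}^pC_{xst}$ occurs in the product of the other with some $C_{s_1}\cdots C_{s_r}$. By positivity, star operations preserve compatibility.

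By Shi's lemma ([Sh, Lemma 18.3.2]; see [Xi, §2.2]), right star operations carry any element into the left cell of some $w_I$. The rotations of the affine Dynkin diagram allowed in that lemma only change $I$. Thus every element is compatible. ∎

## 5. Characters and supports

Write $\operatorname{Alt}(f)=\sum_{x\in W}\operatorname{sgn}(x)\,x(f)$, and let $f\mapsto f^{(\ell)}$ be the ring homomorphism $e^\mu\mapsto e^{\ell\mu}$.

The first lemma is a multigraded form of the Poincaré series argument of [NPV, §3].

**Lemma 5.1.** *Let $M$ be a finite-dimensional $G$-module with $V(M)\subseteq Z$, and let $\nu\in X$. The part of $\operatorname{Alt}(e^\rho)\operatorname{ch}M$ supported on $\nu+pY$ equals $e^\nu f^{(p)}$ for some $f\in K_Z$.*

*Proof.* By [FP, SFB], $H=H^\bullet(N_1,M)$ is a finite graded $B$-equivariant module over $k[\mathfrak n^{(1)}]$, with linear functions in degree $2$. It is supported on $V(M)\cap\mathfrak n$. We identify $\mathfrak n^{(1)}$ with $\mathfrak n$ using the $\mathbb F_p$-structure, over which all nilpotent orbits are defined.

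Each weight occurs only finitely often in the normalized Hochschild complex. Taking Euler characteristics gives
$$\sum_i(-1)^i\operatorname{ch}H^i=\frac{\operatorname{ch}M}{\operatorname{ch}k[N_1]}=\operatorname{ch}M\cdot\prod_{\alpha>0}\frac{1-e^\alpha}{1-e^{p\alpha}} .$$
Since $N_1$ acts trivially on $H$, the weight spaces in a coset $\kappa+pY$ form an equivariant direct summand. After twisting by $-\kappa$, this summand is the Frobenius pullback of a sheaf in $D_Z$.

Let $f$ be the class of that sheaf. By (4.1), the part of $\operatorname{ch}M\prod_{\alpha>0}(1-e^\alpha)$ supported on $\kappa+pY$ is $e^\kappa f^{(p)}$. Finally, $\prod_{\alpha>0}(1-e^\alpha)$ equals $\operatorname{Alt}(e^\rho)$ up to a sign and a monomial. ∎

**Lemma 5.2.** *Let $O\not\subseteq Z$ be an orbit with associated cocharacter $\phi$. Let $\ell$ be a prime with $|\langle\alpha,\phi\rangle|<2\ell$ for all roots $\alpha$. Then, for all $f\in K_Z$ and $\nu\in X$, the Laurent polynomial*
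$$\operatorname{Alt}(e^\nu f^{(\ell)})\big/\operatorname{Alt}(e^\rho)$$
*vanishes at $\phi(\zeta_\ell)$.*

*Proof.* Take $\phi$ antidominant and associated with $u\in O$, so that $u\in\mathfrak g_2\subseteq\mathfrak n$. Let $L$ be the centralizer of $\phi$, with Weyl group $W_L$ and Borel subgroup $B_L=B\cap L$.

For a $W_L$-fixed point $\tau$ of $\operatorname{Spec}\mathbb C[X]$, let $I_\tau$ be the ideal generated by the $W_L$-invariant functions vanishing at $\tau$. The Borel presentation of K-theory reads $K(L/B_L)\otimes\mathbb C=\mathbb C[X]/I_1$.

The subvariety $L/B_L\times\{u\}$ of $\widetilde{\mathcal N}\subset G/B\times\mathfrak g$ is fixed pointwise by the subgroup $\{(\phi(t),t)\}$ of $G\times\mathbb G_m$. Restrict to it in K-theory, equivariantly for this subgroup, and set $t=-1$. This sends $\mathcal O(\mu)\langle n\rangle$ to
$$(-1)^{n+\langle\mu,\phi\rangle}e^\mu \bmod I_1 .$$
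Objects of $D_Z$ restrict to zero, since $u\notin Z$. Therefore $K_Z\subseteq I_{\phi(-1)}$.

Put $\tau=\phi(\zeta_\ell)$, so that $\tau^\ell=\phi(-1)$. By (F1), $K_Z$ is $W$-stable. Hence
$$x(e^\nu f^{(\ell)})\in I_\tau\quad\text{for every }x\in W.$$
Let $\operatorname{Alt}_L$ be antisymmetrization over $W_L$. The Demazure operator $\partial(F)=\operatorname{Alt}_L(F)/\operatorname{Alt}_L(e^\rho)$ is a $\mathbb C[X]^{W_L}$-linear endomorphism of $\mathbb C[X]$, so it preserves $I_\tau$. Summing over coset representatives, we have
$$\frac{\operatorname{Alt}(e^\nu f^{(\ell)})}{\operatorname{Alt}(e^\rho)}\cdot\prod_{\alpha>0,\ \langle\alpha,\phi\rangle\neq0}(1-e^{-\alpha})=\sum_{x\in W_L\backslash W}\operatorname{sgn}(x)\,\partial\big(x(e^\nu f^{(\ell)})\big).$$
The right side vanishes at $\tau$. The product over roots does not, by the hypothesis on $\ell$. ∎

## 6. Proofs of Theorems B and C

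We use the character formula of Riche and Williamson [RW, §8], which holds in every characteristic. Let $\lambda+\rho=w_\lambda\nu$ as in Section 1, let $W_\nu$ be the stabilizer of $\nu$ in $W_a$, and put $f={}^pb_{w_\lambda}$.

Write $f=\sum_{y\in{}^fW}n(y)\,(1\otimes y)$. Extend $n$ to $W_a$ by $n(xy)=\operatorname{sgn}(x)n(y)$ for $x\in W$. This function is right $W_\nu$-invariant, because $w_\lambda$ is maximal in its coset. The formula says that
$$\operatorname{Alt}(e^\rho)\operatorname{ch}T(\lambda)=\sum_{y\in W_a/W_\nu}n(y)\,e^{y\nu}.\tag{6.1}$$
Since $f=\sum_\mu n(t_\mu)e^\mu$, the part of (6.1) supported on $\nu+pY$ is $e^\nu f^{(p)}$. Moreover,
$$|W_\nu|\operatorname{ch}T(\lambda)=\operatorname{Alt}(e^\nu f^{(p)})\big/\operatorname{Alt}(e^\rho).\tag{6.2}$$

**Lemma 6.1.** *Suppose that $\sum_y a_yb_y\in K_Z$, with all $a_y\ge0$. Then $O_y\subseteq Z$ whenever $a_y>0$.*

*Proof.* Suppose that $a_x>0$ and $O_x\not\subseteq Z$. Let $\phi$ be the cocharacter of $O_x$. Choose a prime $\ell>h$ large enough that Lemma 5.2 applies and that ${}^\ell b_y=b_y$ whenever $a_y\neq0$.

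Let $M$ be the tilting module $\bigoplus_yT(y\rho-\rho)^{\oplus a_y}$ in characteristic $\ell$, where $W_a$ now acts with translations scaled by $\ell$. By (6.2) in characteristic $\ell$ and Lemma 5.2, $\operatorname{ch}M$ vanishes at $\phi(\zeta_\ell)$. Proposition 3.2 in characteristic $\ell$ then gives $O_x\not\subseteq V(M)$.

This contradicts the inclusion $O_x\subseteq V(T(x\rho-\rho))$, which holds for $\ell>h$ by [AHR1, Theorem 1.1(1)]. ∎

**Proof of Theorem C.** By Proposition 4.2, ${}^pb_w\in K_{\overline{O_w}}$. Lemma 6.1 gives the first assertion.

By unitriangularity, for each $Z$ the elements ${}^pb_y$ with $O_y\subseteq Z$ have the same span as the corresponding $b_y$. This span is a $W_a$-submodule. Hence $y\le_R^pw$ implies $O_y\subseteq\overline{O_w}$, which gives the second assertion. By positivity, nothing is lost by having specialized at $v=1$. ∎

**Proof of Theorem B.** Put $w=w_\lambda$. Lemma 5.1 and (6.1) give ${}^pb_w\in K_{V(T(\lambda))}$. Since $b_w$ occurs in ${}^pb_w$, Lemma 6.1 gives
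$$\overline{O_w}\subseteq V(T(\lambda)).$$

Conversely, suppose that $u\in V(T(\lambda))$ lies outside $Z=\overline{O_w}$, and let $\phi$ be associated with $u$. Since $u^{[p]}=0$, (3.1) shows that Lemma 5.2 applies with $\ell=p$. Proposition 4.2 gives ${}^pb_w\in K_Z$. By (6.2) and Lemma 5.2,
$$(\operatorname{ch}T(\lambda))(\phi(\zeta_p))=0 .$$
This contradicts Proposition 3.2. Hence $V(T(\lambda))=\overline{O_w}$. ∎

## References

- [AB] L. Avramov, R.-O. Buchweitz, *Support varieties and cohomology over complete intersections*, Invent. Math. 142 (2000).
- [AH1] P. Achar, W. Hardesty, *Co-t-structures on derived categories of coherent sheaves and the cohomology of tilting modules*, Represent. Theory 28 (2024).
- [AH2] P. Achar, W. Hardesty, *Silting complexes of coherent sheaves and the Humphreys conjecture*, Duke Math. J. 173 (2024); arXiv:2106.04268.
- [AHR1] P. Achar, W. Hardesty, S. Riche, *On the Humphreys conjecture on support varieties of tilting modules*, Transform. Groups 24 (2019).
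- [AHR2] P. Achar, W. Hardesty, S. Riche, *Conjectures on tilting modules and antispherical p-cells*, arXiv:1812.09960.
- [AMRW] P. Achar, S. Makisumi, S. Riche, G. Williamson, *Koszul duality for Kac–Moody groups and characters of tilting modules*, J. Amer. Math. Soc. 32 (2019).
- [AR1] P. Achar, S. Riche, *Reductive groups, the loop Grassmannian, and the Springer resolution*, Invent. Math. 214 (2018).
- [AR2] P. Achar, S. Riche, *Tilting modules for reductive algebraic groups: characters and support varieties*, arXiv:2511.05063.
- [ARd] P. Achar, L. Rider, *The affine Grassmannian and the Springer resolution in positive characteristic*, Compos. Math. 152 (2016).
- [Be1] R. Bezrukavnikov, *Cohomology of tilting modules over quantum groups and t-structures on derived categories of coherent sheaves*, Invent. Math. 166 (2006).
- [Be2] R. Bezrukavnikov, *Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group*, Israel J. Math. 170 (2009).
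- [BFRSW] J. Baine, T. Fell, A. Romanov, A. Sherman, G. Williamson, *A remarkable functor on G-modules*, arXiv:2505.07144.
- [BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. Éc. Norm. Supér. 45 (2012).
- [Co] B. Cooper, *On the support varieties of tilting modules*, J. Pure Appl. Algebra 214 (2010).
- [DNP] C. Drupieski, D. Nakano, B. Parshall, *Differentiating the Weyl generic dimension formula and support varieties for quantum groups*, arXiv:0905.4707.
- [FP] E. Friedlander, B. Parshall, *Support varieties for restricted Lie algebras*, Invent. Math. 86 (1986).
- [Ha1] W. Hardesty, *Support varieties of line bundle cohomology groups for $SL_3(k)$*, arXiv:1408.2273.
- [Ha2] W. Hardesty, *On support varieties and the Humphreys conjecture in type A*, Adv. Math. 329 (2018).
- [HM] C. Hague, G. McNinch, *Some good-filtration subgroups of simple algebraic groups*, J. Pure Appl. Algebra 217 (2013).
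- [Hu] J. Humphreys, *Comparing modular representations of semisimple groups and their Lie algebras*, in Modular Interfaces, Amer. Math. Soc., 1997.
- [IY] O. Iyama, D. Yang, *Silting reduction and Calabi–Yau reduction of triangulated categories*, Trans. Amer. Math. Soc. 370 (2018).
- [Ja1] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
- [Ja2] J. C. Jantzen, *Representations of Lie algebras in prime characteristic*, in Representation Theories and Algebraic Geometry, Kluwer, 1998.
- [Ja3] J. C. Jantzen, *Nilpotent orbits in representation theory*, in Lie Theory, Progr. Math. 228, 2004.
- [Je] L. T. Jensen, *The ABC of p-cells*, Selecta Math. 26 (2020).
- [JW] L. T. Jensen, G. Williamson, *The p-canonical basis for Hecke algebras*, arXiv:1510.01556.
- [Lu] G. Lusztig, *Cells in affine Weyl groups IV*, J. Fac. Sci. Univ. Tokyo 36 (1989).
- [LX] G. Lusztig, N. Xi, *Canonical left cells in affine Weyl groups*, Adv. Math. 72 (1988).
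- [MR] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, J. Eur. Math. Soc. 20 (2018).
- [NP] C. Negron, J. Pevtsova, *Hypersurface support for noncommutative complete intersections*, Nagoya Math. J. 247 (2022).
- [NPV] D. Nakano, B. Parshall, D. Vella, *Support varieties for algebraic groups*, J. Reine Angew. Math. 547 (2002).
- [Pr] A. Premet, *Nilpotent orbits in good characteristic and the Kempf–Rousseau theory*, J. Algebra 260 (2003).
- [RW] S. Riche, G. Williamson, *Smith–Treumann theory and the linkage principle*, Publ. Math. IHÉS 136 (2022).
- [SFB] A. Suslin, E. Friedlander, C. Bendel, *Support varieties for infinitesimal group schemes*, J. Amer. Math. Soc. 10 (1997).
- [Sh] J.-Y. Shi, *The Kazhdan–Lusztig Cells in Certain Affine Weyl Groups*, Lecture Notes in Math. 1179, 1986.
- [Wi] G. Williamson, *Schubert calculus and torsion explosion*, J. Amer. Math. Soc. 30 (2017).
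- [Xi] N. Xi, *The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$*, Mem. Amer. Math. Soc. 157 (2002).
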